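\documentclass{article}
\usepackage[letterpaper,margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{asm}{Assumption}[section]
\newtheorem{cond}{Condition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\gX}{\mathcal{X}}
\newcommand{\gN}{\mathcal{N}}
\newcommand{\gO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Subcubic-Time Methods for Solving\\ Black-Box Convex Minimization Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the arithmetic cost of minimizing a convex function of $d$ variables to high accuracy from values and subgradients. The cutting-plane methods of Lee, Sidford, and Wong (FOCS 2015) and Jiang, Lee, Song, and Wong (STOC 2020) use $\tO(d^3)$ operations besides their oracle calls. This is a natural barrier: about $d$ cuts are needed, they arrive one at a time, and each requires a dense matrix--vector product. We break this barrier. Our randomized method minimizes any Lipschitz convex function with $\tO(d^{22/15})$ oracle calls and $\tO(d^{2.94})$ further operations, and depends only polylogarithmically on the accuracy. Its total cost is subcubic whenever an oracle call costs $\gO(d^{1.53})$. The same bounds hold for monotone affine variational inequalities over convex sets given by oracles.
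\end{abstract}

\section{Introduction}

Let $f:\R^d\to\R$ be a convex function, let $F(x)\in\partial f(x)$ be a subgradient operator, and let $\gX\subseteq\R^d$ be compact and convex. We consider the problem
\begin{equation}\label{eq:prob}
\min_{x\in\gX} f(x),
\end{equation}
which is the monotone variational inequality (MVI) associated with $\partial f$. The function is available only through an oracle for $(f(x),F(x))$. Our question is how much computation is needed to solve \eqref{eq:prob} to high accuracy.

For smooth problems, the number of Newton-type steps is now understood. With a Lipschitz Hessian, $\Theta(\eps^{-2/7})$ steps are necessary and sufficient for minimization \cite{ms13,ass19,kg22,chjjs22}. For general MVIs, X.~Zhang et al.~\cite{zhang26opt} recently attained the optimal count $\gO(\eps^{-2/5})$, and H.~Zhang et al.~\cite{zhang26match} obtained it independently up to logarithms. A Newton step costs about one matrix multiplication, that is, $d^{\omega}$ operations with $\omega<2.38$. It thus processes $d$ vectors of information for much less than the price of $d$ matrix--vector products. However, the number of steps is polynomial in $1/\eps$ and in the smoothness constants.

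At high accuracy, or without smoothness, cutting-plane methods are faster. Apart from oracle calls, the ellipsoid method \cite{ny83} uses $\tO(d^4)$ operations and Vaidya's method \cite{vaidya96} uses $\tO(d^{\omega+1})$. Lee, Sidford, and Wong \cite{lsw15} reduced the cost to $\tO(d^3)$. Jiang, Lee, Song, and Wong \cite{jlsw20} removed the extra logarithms and gave evidence that their cost of $d^2$ per cut is optimal. The obstacle is that each cut has to be multiplied by a dense matrix before the next query can be chosen. Interior-point methods go below $d^3$ on explicit problems such as linear programs \cite{cls19}. We are not aware of any earlier high-accuracy method that does so for a black-box convex function.

\paragraph{Our results.} We solve \eqref{eq:prob} with $\tO(d^{2.94})$ operations and $\tO(d^{22/15})$ oracle calls; see Table~\ref{tab}. The method obtains its cuts in batches, so that fast matrix multiplication applies to them as it does to a Jacobian. There are two components.

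The outer loop samples subgradients around an extrapolated point. Each batch either supplies many useful cuts or certifies a decrease in the objective. The certificate holds only for most of a Gaussian distribution, and we use Gaussian isoperimetry to recover the probability mass that is lost.

The inner loop is a cutting-plane method whose potential is a quadratic function. It needs only $\tO(d)$ rank-one updates in total. Its analysis also limits how much its metric can expand, which the outer loop requires.

The speedup is paid for with more oracle calls than a cutting-plane method uses. It covers convex minimization and monotone affine VIs. We do not obtain it for general nonlinear monotone operators.

\begin{table}[htbp]
\centering
\begin{tabular}{lcc}
\toprule
Method & Oracle calls & Other operations\\
\midrule
Ellipsoid method \cite{ny83} & $d^2$ & $d^4$\\
Vaidya \cite{vaidya96} & $d$ & $d^{\omega+1}$\\
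Lee et al.~\cite{lsw15}, Jiang et al.~\cite{jlsw20} & $d$ & $d^3$\\
Theorem~\ref{thm:main} & $d^{22/15}$ & $d^{2.94}$\\
\bottomrule
\end{tabular}
\caption{High-accuracy methods for \eqref{eq:prob}, up to polylogarithmic factors.}\label{tab}
\end{table}

\paragraph{AI Usage.} An AI system produced the results and the text. The proofs have not been machine-checked.

\subsection{Related Works}

\paragraph{High-order and parallel methods.} The methods of \cite{zhang26opt,zhang26match} take steps much longer than the range of their local model. They can do so because only the deviation from a predicted point has to stay within that range. This principle is our starting point. We apply it to Gaussian smoothing, which was used for parallel optimization in \cite{dbw12}. Bubeck et al.~\cite{bjlls19} observed that one batch of Gaussian samples describes the smoothed function on a whole ball, and obtained $\tO(d^{1/3}\eps^{-2/3})$ rounds in the parallel model of Nemirovski \cite{nem94}; see also \cite{jst24}. The work of these methods is polynomial in $1/\eps$. The same is true of Newton methods that reuse a Hessian \cite{dcj23}. Our step toward a point that satisfies level cuts comes from Lan's accelerated bundle-level method \cite{lan15}. Accepting a point after a long run of samples without a mistake is Angluin's test \cite{angluin88}.

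\paragraph{Cutting-plane methods.} Atkinson and Vaidya \cite{av95} bound the number of cuts by a determinant argument and reset a cut when its slack doubles. Our inner loop combines these ideas with the quadratic surrogates of the online Newton step \cite{hak07}. It adds a rule that flattens a surrogate without moving the center, and the potential gains an amount linear in the new range of that surrogate. Collecting rank-one updates and applying them in blocks is standard in dynamic matrix inversion \cite{sankowski04,cls19}.

\section{Preliminaries}

\paragraph{Notations.} We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $\|x\|_H=\sqrt{x^\top Hx}$. The standard Gaussian measure on $\R^d$ is $\gamma$, and the standard normal distribution function is $\Psi$. For a subspace $V$, we denote its Gaussian measure, unit ball, and orthogonal projection by $\gamma_V$, $B_V$, and $P_V$. The notation $\tO(\cdot)$ hides polylogarithmic factors in the dimension, the inverse relative accuracy, and the inverse failure probability.

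\subsection{Problem Setup}

\begin{asm}\label{asm:X}
The set $\gX$ is nonempty, closed, convex, and contained in a known ball of radius $D$.
\end{asm}

\begin{asm}\label{asm:f}
The function $f:\R^d\to\R$ is convex and $G$-Lipschitz. An oracle call at $x$ returns $f(x)$, a subgradient $F(x)$, and the projection of $x$ onto $\gX$. The map $F$ is Borel measurable.
\end{asm}

\begin{dfn}
A point $\hat x\in\gX$ is an $\eps$-solution of \eqref{eq:prob} if $f(\hat x)\le\min_{\gX}f+\eps$.
\end{dfn}

We count exact operations on real numbers. Comparisons, square roots, and standard normal samples have unit cost.

\subsection{Rectangular Matrix Multiplication}

Let $\omega(t)$ be the exponent of a matrix product with dimensions $d,d,d^t$. It does not depend on the order of the three dimensions and is convex in $t$ \cite{lr83}. Le Gall \cite{legall12} proved that $\omega(t)=2$ for $t\le0.3$ and that $\omega(0.7)<2.16$.

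\begin{lem}\label{lem:mm}
Fix $\eta>0$. For $d^{1/5}\le M\le 2d^{7/10}$, a matrix product with dimensions $\tO(d),\tO(d),\tO(M)$, in any order, costs $\tO(d^{29/15+\eta}M^{1/3})$ operations.
\end{lem}
\begin{proof}
The inequality $\omega(t)\le 29/15+t/3$ holds at $t=1/5$ and at $t=7/10$, hence between them by convexity. Round $\log_dM$ to a fixed grid in $[1/5,7/10]$ of mesh at most $\eta$, and absorb the logarithmic factors by splitting the matrices into blocks.
\end{proof}

\subsection{Gaussian Measures of Convex Sets}

\begin{prop}\label{prop:classical}
The following hold in every dimension.
\begin{enumerate}
\item[(i)] \emph{Isoperimetry \cite{borell75}.} For closed $A$ and $u\ge0$, the $u$-neighborhood of $A$ has Gaussian measure at least $\Psi(\Psi^{-1}(\gamma(A))+u)$.
\item[(ii)] \emph{Ehrhard \cite{ehrhard83}.} For convex $K$, the function $w\mapsto\Psi^{-1}(\gamma(K-w))$ is concave.
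\item[(iii)] \emph{Landau--Shepp \cite{ls70}.} If $K$ is convex and $\gamma(K)\ge\Psi(h)$ with $h>0$, then $\gamma(tK)\ge\Psi(th)$ for $t\ge1$.
\item[(iv)] \emph{Pr\'ekopa \cite{prekopa73}.} For convex $K$ and an orthogonal decomposition $V\oplus W$, the function $x\mapsto\gamma_W\{w:x+w\in K\}$ is log-concave on $V$.
\end{enumerate}
\end{prop}

We will change the mean and the covariance of a Gaussian many times. The next lemma bounds the effect.

\begin{lem}\label{lem:gauss}
Let $\Sigma\succ0$.
\begin{enumerate}
\item[(a)] If $K$ is closed and convex, $\gN(y,\Sigma)(K)\ge p>1/2$, and $0\prec\Sigma'\preceq\Sigma$, then $\gN(y,\Sigma')(K)\ge p$.
\item[(b)] If $X\succeq-I/2$, the total variation distance between $\gN(0,I+X)$ and $\gN(0,I)$ is at most $\|X\|_F/2$.
\item[(c)] If $\|y'-y\|_{\Sigma^{-1}}\le\tau\le1$, then $\gN(y',\Sigma)(A)\le e\,\gN(y,\Sigma)(A)+e^{-1/(8\tau^2)}$ for every Borel set $A$.
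\end{enumerate}
\end{lem}
\begin{proof}
(a) We may assume $K\ne\R^d$. The function $h(w)=\Psi^{-1}(\gN(y+w,\Sigma')(K))$ is finite, and it is concave by Proposition~\ref{prop:classical}(ii). Let $v$ be a supergradient at $0$ and let $Z\sim\gN(0,\Sigma-\Sigma')$. Then
\[
p\le\E\,\Psi(h(Z))\le\E\,\Psi(h(0)+\ip vZ)=\Psi\Bigl(h(0)\big/\sqrt{1+v^\top(\Sigma-\Sigma')v}\Bigr).
\]
Thus $h(0)>0$ and $\Psi(h(0))\ge p$.

(b) Since $x-\log(1+x)\le x^2$ for $x\ge-1/2$, the relative entropy is at most $\|X\|_F^2/2$. Apply Pinsker's inequality.

(c) Put $t=\|y'-y\|_{\Sigma^{-1}}$. Under $\gN(y',\Sigma)$, the logarithm of the density ratio has law $\gN(t^2/2,t^2)$. It exceeds $1$ with probability at most $e^{-1/(8\tau^2)}$.
\end{proof}

\section{Main Result}

\begin{thm}\label{thm:main}
Under Assumptions \ref{asm:X} and \ref{asm:f}, for every $0<\eps\le GD$ and $0<\beta<1$, there is a randomized algorithm that returns an $\eps$-solution with probability at least $1-\beta$ using
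\[
\tO\bigl(d^{22/15}\bigr)\ \text{oracle calls}\qquad\text{and}\qquad \tO\bigl(d^{2.94}\bigr)\ \text{other operations}.
\]
The hidden factors are polynomial in $\log(2dGD/(\eps\beta))$.
\end{thm}

If an oracle call costs $\gO(d^{1.47})$ operations, the total cost is $\tO(d^{2.94})$. The calls are made in batches, so a dense $d\times d$ matrix inside the oracle does not increase the bound. This gives the following consequence for variational inequalities, which we prove in Section~\ref{sec:total}.

\begin{cor}\label{cor:vi}
Let $J+J^\top\succeq0$ and $\|J\|,\|c\|\le1$. Let $\gX$ be a nonempty closed convex subset of the unit ball, given by projection and linear optimization oracles. With probability at least $1-\beta$, we can find $\hat x\in\gX$ such that
\[
\ip{J\hat x+c}{x-\hat x}\ge-\eps\qquad\forall x\in\gX,
\]
using $\tO(d^{22/15})$ oracle calls and $\tO(d^{2.94})$ other operations, including all products with $J$.
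\end{cor}

Until Section~\ref{sec:total}, we assume that $f$ is $1$-Lipschitz and $0<\eps\le1/2$, and we solve the following \emph{level problem}. Given $\ell\ge f(0)-1$, either find $y\in\R^d$ with $f(y)\le\ell+\eps$, or report correctly that $f>\ell-\eps$ on the unit ball. If the oracle ever returns a zero subgradient, we have found a global minimizer and stop. The next two sections describe the two loops of the method.

\section{Outer Loop: Extrapolated Sampling of Cuts}

A query at $x$ gives the linear minorant $f_x(w)=f(x)+\ip{F(x)}{w-x}$. We write the inequality $f_x(w)\le\ell$ as $\ip gw\le b$ with $g=F(x)$, and call it the \emph{cut at $x$}.

Choose an integer $N_*=\gO(d\log^3(2d/\eps))$ and numbers $\tau,\mu$ such that
\begin{equation}\label{eq:inner-par}
\tau=\frac1{4+8\log_2N_*},\qquad \mu=\sqrt{\frac\tau{24}},\qquad N_*\ge\frac{150\,d}{\tau^2}\log\Bigl(1+\frac{N_*^2}{\eps^2}\Bigr).
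\end{equation}
A sufficiently large constant multiple of $d\log^3(2d/\eps)$ meets the last requirement.

The inner loop maintains a \emph{center} $z$, vectors $a_1,\dots,a_m$, and \emph{ranges} $\lambda_1,\dots,\lambda_m\ge1$. Initially $m=0$ and $z=0$. Its \emph{metric} and its \emph{load} are
\[
H=I+\tau\sum_{i=1}^m\frac{a_ia_i^\top}{\lambda_i},\qquad N=\sum_{i=1}^m\lambda_i.
\]
A cut is \emph{close} if $\ip gz+\mu\|g\|_{H^{-1}}>b$, that is, if some $w$ with $\|w-z\|_H\le\mu$ violates it. The operation \textsf{Insert} takes a close cut, appends one vector, moves $z$, and may increase some ranges. We need two properties of it, both proved in Section~\ref{sec:inner}.

\begin{cond}\label{cond:inner}
Suppose that \textsf{Insert} is applied only to close cuts and only when $N<N_*$.
\begin{enumerate}
\item[(a)] If some $x^*$ with $\|x^*\|\le1$ satisfies $\ip g{x^*}\le b-\eps\|g\|$ for every inserted cut, then $N<N_*$ always holds.
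\item[(b)] Let $1\le k\le M$. For the current state, let $\bar H=I+\tau\sum_ia_ia_i^\top/\bar\lambda_i$, where $1\le\bar\lambda_i\le\lambda_i\le M\bar\lambda_i$. If further insertions increase the load by at most $k$, the resulting center $z'$ satisfies $\|z'-z\|_{\bar H}^2\le30Mk$.
\end{enumerate}
\end{cond}

The outer loop keeps a Gaussian $\gN(y,s^2\bar H^{-1})$ that lies mostly in a sublevel set of $f$. Here $\bar H$ is always defined as in Condition~\ref{cond:inner}(b), from \emph{lagged ranges} $\bar\lambda_i\le\lambda_i$. The lag is needed because widening the Gaussian loses probability mass and must be done slowly. We fix
\begin{equation}\label{eq:outer-par}
c_0=10^{-6},\qquad s=\frac{c_0\mu}{10\sqrt d},\qquad M_0=2d^{1/5},\qquad M_1=2d^{7/10}.
\end{equation}
Each round has a lag parameter $M\in[M_0,M_1]$, which determines
\begin{equation}\label{eq:round-par}
k=M^{1/3},\qquad \alpha=\frac{\tau s}{6k^2},\qquad u=\frac{\alpha\mu}{5s}=\frac{\tau\mu}{30k^2},\qquad q=\Bigl\lceil\frac6{c_0u}\log\frac R\beta\Bigr\rceil.
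\end{equation}
Here $R=\tO(d)$ bounds the number of rounds plus the number of insertions. Theorem~\ref{thm:outer} provides such a bound regardless of the value of $q$.

\begin{algorithm}[htbp]
\caption{\textsf{Extrapolated-Cut-Sampling}$(f,\ell,\eps,\beta)$}\label{alg:outer}
\begin{algorithmic}[1]
\State Start the inner loop with no cuts. Set $y=0$ and $\Delta=2$.
\While{$\Delta>\eps$}
\State If $\max_i\lambda_i/\bar\lambda_i>M_1$, \emph{restart}: set $y=0$, $\Delta=2$, and $\bar\lambda_i=\lambda_i$ for all $i$.
\State Set $M=\max\{M_0,\max_i\lambda_i/\bar\lambda_i\}$ and use \eqref{eq:round-par}. If $M>M_0$, let $j$ attain the maximum.
\State Query a batch of $(\lfloor k\rfloor+1)q$ independent points from $\gN((1-\alpha)y+\alpha z,\ s^2\bar H^{-1})$.
\State Scan their cuts in order, and \textsf{Insert} each cut that is close when it is reached, until:
\Statex \qquad\qquad $N\ge N_*$, in which case \textbf{return} ``$f>\ell-\eps$ on the unit ball''; or
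\Statex \qquad\qquad the load has grown by more than $k$ in this round (a \emph{null} round); or
\Statex \qquad\qquad $q$ consecutive cuts were not close (a \emph{serious} round).
\State Set $\bar\lambda_i=1$ for the vectors appended in this round.
\If{the round is serious}
\State With the updated center $z$, set $y\gets(1-\alpha)y+\alpha z$ and $\Delta\gets(1-\alpha)\Delta$.
\State If $M>M_0$, set $\bar\lambda_j\gets(1+c_0u)\bar\lambda_j$.\label{line:repair}
\EndIf
\EndWhile
\State \Return $y$
\end{algorithmic}
\end{algorithm}

Every insertion raises the load by at least one, so a scan always stops within its batch. A restart keeps the state of the inner loop.

A serious round certifies progress at all but a small fraction of the Gaussian. Summed over the rounds, these fractions far exceed one. We compensate for them using the margin $\mu$ around the center, which enlarges the set on which progress is certified. New cuts may destroy this margin in some directions, but the Gaussian is then narrowed in the same directions. The next lemma shows that the two effects together always gain mass.

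\begin{lem}\label{lem:regen}
Let $\R^d=V\oplus W$ be an orthogonal decomposition, let $0<u\le1$, and let $K,K'$ be closed convex sets with
\[
\gamma(K)\ge\tfrac34-c_0u,\qquad \gamma\bigl((K+uB_W)\setminus K'\bigr)\le c_0u.
\]
Then $\gN(0,\Sigma)(K')\ge\frac34+c_0u$ whenever $0\prec\Sigma\preceq\frac1{25}P_V+P_W$.
\end{lem}
\begin{proof}
For $x\in V$, let $p(x)$ and $p'(x)$ be the $\gamma_W$-measures of the sections of $K$ and $K'$ over $x$.

Suppose first that $\gamma_V\{0.01\le p\le0.99\}\ge0.01$. On this set $|\Psi^{-1}(p)|\le2.33$, and the normal density exceeds $10^{-3}$ on $[-3.33,3.33]$. Isoperimetry in each section gives $\gamma(K+uB_W)\ge\gamma(K)+10^{-5}u$. Therefore
\[
\gamma(K')\ge\tfrac34+(10^{-5}-2c_0)u\ge\tfrac34+c_0u,
\]
and Lemma~\ref{lem:gauss}(a) gives the claim.

Otherwise $\gamma_V\{p>0.99\}\ge\gamma(K)-0.02$. Since $\E(p-p')_+\le\gamma(K\setminus K')\le c_0$, Markov's inequality gives $\gamma_V\{p-p'>0.01\}\le100c_0$. Hence $C=\{p'\ge0.98\}$ has $\gamma_V(C)\ge0.72>\Psi(1/2)$. This set is convex by Proposition~\ref{prop:classical}(iv), so part (iii) gives $\gamma_V(5C)\ge\Psi(5/2)>0.99$. Under the covariance $\frac1{25}P_V+P_W$, the set $K'$ thus has measure at least $0.99\cdot0.98$. Apply Lemma~\ref{lem:gauss}(a) again.
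\end{proof}

\begin{thm}\label{thm:outer}
Under Condition~\ref{cond:inner}, Algorithm~\ref{alg:outer} solves the level problem with probability at least $1-\beta$. On every run, the values $k_t$ of $k$ in its rounds satisfy
\begin{equation}\label{eq:sumk}
\sum_tk_t=\tO(d).
\end{equation}
\end{thm}

\begin{proof}
We first prove \eqref{eq:sumk}. A final round in which $N$ reaches $N_*$ contributes at most $M_1^{1/3}$. The other rounds fall into three groups.

\emph{Null rounds.} Each raises the load by more than its value of $k$. Together they contribute at most $N_*$.

\emph{Serious rounds with $M>M_0$.} Consider those with $M\in[\bar M,2\bar M)$, and charge each to its index $j$. Such an index has $\lambda_j\ge\bar M$. Ranges never decrease, so there are at most $N_*/\bar M$ such indices. Each charge multiplies $\bar\lambda_j$ by $1+c_0u$, where $1/u=\tO(\bar M^{2/3})$. Since $\bar\lambda_j$ never decreases and stays in $[1,N_*]$, an index is charged $\tO(\bar M^{2/3})$ times. These rounds contribute
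\[
\tO\bigl((N_*/\bar M)\cdot\bar M^{2/3}\cdot\bar M^{1/3}\bigr)=\tO(d),
\]
and $\gO(\log(2d))$ values of $\bar M$ cover all cases.

\emph{Serious rounds with $M=M_0$.} Each multiplies $\Delta$ by $1-\alpha$, so at most $\tO(\sqrt d\,M_0^{2/3})$ of them occur without an intervening restart. When index $i$ causes a restart, either it was appended after the previous restart, or $\bar\lambda_i$ is at least its range at that restart. In both cases the load has since grown by at least $\lambda_i-\bar\lambda_i\ge M_1/2$. There are thus at most $2N_*/M_1$ restarts, and these rounds contribute
\[
\tO\bigl((N_*/M_1)\sqrt d\,M_0\bigr)=\tO\bigl(d^{3/10+1/2+1/5}\bigr)=\tO(d).
\]
This proves \eqref{eq:sumk}. As there are at most $N_*$ insertions, it also justifies the choice of $R$.

We turn to correctness. If $\|x^*\|\le1$ and $f(x^*)\le\ell-\eps$, every cut satisfies $\ip g{x^*}\le b-\eps\le b-\eps\|g\|$. By Condition~\ref{cond:inner}(a), the load never reaches $N_*$. So the report ``$f>\ell-\eps$'' is always correct.

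Next consider the beginning of a scan, or the moment just after an insertion. Conditionally on the samples scanned so far, the remaining samples are independent draws from the sampling distribution $\hat\nu$ of the round. If the points whose cuts are currently close have $\hat\nu$-measure above $c_0u/6$, the next $q$ samples all miss them with probability at most $\beta/R$. There are at most $R$ such moments. Hence, with probability at least $1-\beta$, every serious round satisfies
\begin{equation}\label{eq:test}
\hat\nu(A)\le c_0u/6,\qquad A=\{x:\text{the cut at $x$ is close at the end of the scan}\}.
\end{equation}
Assume this event, and let $S(\Delta)=\{x:f(x)\le\ell+\Delta\}$. We claim that between rounds
\begin{equation}\label{eq:inv}
\gN(y,s^2\bar H^{-1})\bigl(S(\Delta)\bigr)\ge3/4.
\end{equation}
This suffices. A closed convex set that misses the mean of a Gaussian has measure at most $1/2$, so \eqref{eq:inv} implies $f(y)\le\ell+\Delta$.

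At the start and after a restart, $y=0$ and $S(2)$ contains the unit ball. Since $\bar H\succeq I$ and $s^2d\le1/4$, Markov's inequality gives \eqref{eq:inv}. A null round only increases $\bar H$, so it preserves \eqref{eq:inv} by Lemma~\ref{lem:gauss}(a).

Now consider a serious round. Let $y,z,\bar H,\Delta$ be the values when the batch is drawn. Let $z',H'$ be the center and metric after the scan, and let $\bar H'$ be the lagged metric just before line~\ref{line:repair}. Then $\bar H'\succeq\bar H$ and $\bar H'\succeq H'$. Define
\[
y'=(1-\alpha)y+\alpha z',\qquad \nu'=\gN(y',s^2\bar H^{-1}),\qquad K=(1-\alpha)S(\Delta)+\alpha z',\qquad K'=S((1-\alpha)\Delta).
\]

By Condition~\ref{cond:inner}(b), the means of $\nu'$ and $\hat\nu$ are at Mahalanobis distance
\[
\frac\alpha s\|z'-z\|_{\bar H}\le\frac{\tau}{6k^2}\sqrt{30k^4}\le\tau.
\]
The parameters \eqref{eq:inner-par} give $N_*\ge150d/\tau^2\ge2^{11}$, and hence $e^{-1/(8\tau^2)}\le N_*^{-88}\le c_0u/2$. Lemma~\ref{lem:gauss}(c) and \eqref{eq:test} therefore yield
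\begin{equation}\label{eq:bad}
\nu'(A)\le c_0u.
\end{equation}
By \eqref{eq:inv}, the set $K$ has measure at least $3/4$ under $\gN(y',(1-\alpha)^2s^2\bar H^{-1})$. Lemma~\ref{lem:gauss}(b) gives
\begin{equation}\label{eq:good}
\nu'(K)\ge\tfrac34-\alpha\sqrt d=\tfrac34-c_0u/2.
\end{equation}

Use the coordinates $x=y'+s\bar H^{-1/2}\xi$, in which $\nu'$ becomes $\gamma$. Put $T=\bar H^{-1/2}\bar H'\bar H^{-1/2}\succeq I$. Let $V$ be the span of the eigenvectors of $T$ with eigenvalue above $25$, and let $W=V^\perp$. Then $T^{-1}\preceq\frac1{25}P_V+P_W$. In the original coordinates, a point of the enlargement of $K$ by $uB_W$ has the form
\[
x=(1-\alpha)x'+\alpha w,\qquad x'\in S(\Delta),\qquad w=z'+\frac s\alpha\bar H^{-1/2}\rho,\qquad \rho\in uB_W.
\]
Here $\|w-z'\|_{H'}\le\|w-z'\|_{\bar H'}\le5su/\alpha=\mu$. If $x\notin A$, the cut at $x$ is not close, so $f_x(w)\le\ell$. Consequently,
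\[
f(x)=f_x(x)=(1-\alpha)f_x(x')+\alpha f_x(w)\le\ell+(1-\alpha)\Delta.
\]
The enlargement is therefore contained in $K'\cup A$. By \eqref{eq:bad} and \eqref{eq:good}, Lemma~\ref{lem:regen} applies with $\Sigma=T^{-1}$ and gives
\[
\gN\bigl(y',s^2(\bar H')^{-1}\bigr)(K')\ge\tfrac34+c_0u.
\]
Finally, line~\ref{line:repair} subtracts a rank-one matrix from $\bar H'$ and leaves it at least $\bar H'/(1+c_0u)$. By Lemma~\ref{lem:gauss}(b), this changes probabilities by at most $c_0u/2$. Thus \eqref{eq:inv} holds after the round.
\end{proof}

\section{Inner Loop: Quadratic Cutting-Plane Method}\label{sec:inner}

We now construct \textsf{Insert}. Each stored cut consists of an affine function $r_i$ with gradient $a_i$, a weight $w_i$, and a range $\lambda_i\in\{1,2,4,\dots\}$. The center $z$ minimizes the quadratic function
\begin{equation}\label{eq:Phi}
\Phi(x)=\frac12\|x\|^2+\sum_{i=1}^m\phi_i(r_i(x)),\qquad \phi_i(r)=w_ir+\frac{\tau r^2}{2\lambda_i},
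\end{equation}
whose Hessian is $H$. We call $v_i=w_i+\tau r_i(z)/\lambda_i$ the \emph{slope} of cut $i$. The optimality condition for $z$ reads
\begin{equation}\label{eq:kkt}
z+\sum_iv_ia_i=0.
\end{equation}

\begin{algorithm}[htbp]
\caption{\textsf{Insert}$(g,b)$}\label{alg:insert}
\begin{algorithmic}[1]
\State Set $a=\mu g/\|g\|_{H^{-1}}$. Append $r(x)=\ip a{x-z}-\mu^2$, with weight $1$ and range $1$.
\State Move $z$ to the minimizer of the new function $\Phi$.
\For{each $i$ with $|r_i(z)|\ge\lambda_i$}
\State \emph{Relax} cut $i$: set $w_i\gets w_i+\tau r_i(z)/(2\lambda_i)$, and then $\lambda_i\gets2\lambda_i$.
\EndFor
\end{algorithmic}
\end{algorithm}

A relaxation preserves the slope $v_i$, so by \eqref{eq:kkt} it does not move the center. Since we insert only when $N<N_*$, we always have $m\le N_*$.

\subsection{Control of the Total Load}

\begin{lem}\label{lem:invariants}
Appending a cut changes $\min\Phi$ by an amount in $[-\tau/16,0]$. Relaxing a cut of range $\lambda$ increases $\min\Phi$ by an amount in $[\tau\lambda/4,\tau\lambda]$. After each insertion, every cut satisfies
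\[
|r_i(z)|<\lambda_i,\qquad |w_i-1|\le\tfrac14,\qquad \tfrac12\le v_i\le\tfrac32.
\]
\end{lem}
\begin{proof}
At the old center, the appended term has value $-\mu^2+\tau\mu^4/2\in[-\mu^2,0]$ and gradient $(1-\tau\mu^2)a$. Let $H_+=H+\tau aa^\top$. Since $\|a\|_{H_+^{-1}}\le\mu$, the center moves by at most $\mu$ in the $H_+$-norm, and this move lowers the value by at most $\mu^2/2$. The first claim follows from $3\mu^2/2=\tau/16$.

Because $H_+\succeq\tau a_ia_i^\top/\lambda_i$, the move changes $r_i(z)$ by at most $\sqrt{\lambda_i/24}$. By induction, $|r_i(z)|<2\lambda_i$ before the relaxations and $|r_i(z)|<\lambda_i$ after them. A relaxation increases $\phi_i(r_i(z))$ by $\tau r_i(z)^2/(4\lambda)$, which gives the second claim.

When a cut of range $\lambda$ is relaxed, it has undergone at most $m$ moves. Hence $\lambda\le\mu^2+m\sqrt{\lambda/24}\le m\sqrt\lambda$, so $\lambda\le N_*^2$. Each cut is therefore relaxed at most $1+2\log_2N_*=1/(4\tau)$ times, and each relaxation changes its weight by at most $\tau$. This proves $|w_i-1|\le1/4$. Finally, $|v_i-w_i|\le\tau\le1/4$.
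\end{proof}

\begin{lem}\label{lem:load}
Algorithm~\ref{alg:insert} satisfies Condition~\ref{cond:inner}(a).
\end{lem}
\begin{proof}
Each cut is close when it is inserted. With $z$ and $H$ taken at that moment,
\[
r_i(x^*)=\frac{\mu}{\|g\|_{H^{-1}}}\bigl(\ip g{x^*-z}-\mu\|g\|_{H^{-1}}\bigr)\le\frac{\mu}{\|g\|_{H^{-1}}}\bigl(\ip g{x^*}-b\bigr)\le-\eps\|a_i\|.
\]
Now consider the state after any insertion. By \eqref{eq:kkt}, the center also minimizes $\frac12\|x\|^2+\sum_iv_ir_i(x)$. Moreover, $\phi_i(r_i(z))\le v_ir_i(z)$. Since $v_i\ge1/2$,
\[
\Phi(z)\le\frac12\|x^*\|^2+\sum_iv_ir_i(x^*)\le\frac12-\frac\eps2\sum_i\|a_i\|.
\]
Relaxing a cut of range $\lambda$ increases $N-m$ by $\lambda$. Lemma~\ref{lem:invariants} thus gives $\Phi(z)\ge\tau(N-m)/4-\tau m/16$. Combining the two bounds,
\begin{equation}\label{eq:budget}
\frac\tau4(N-m)+\frac\eps2\sum_i\|a_i\|\le\frac12+\frac{\tau m}{16}.
\end{equation}
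If $m<8/\tau$, then $N<12/\tau<N_*$. Otherwise \eqref{eq:budget} gives $N\le3m/2$ and $\sum_i\|a_i\|\le m/\eps$. In particular, the set $U$ of cuts that have never been relaxed has at least $m/2$ elements.

When $i\in U$ was inserted, the metric was at least $H_i=I+\tau\sum_{j\in U,\,j<i}a_ja_j^\top$. Hence $\|a_i\|_{H_i^{-1}}\ge\mu$, and the matrix determinant lemma gives
\[
(1+\tau\mu^2)^{m/2}\le\det\Bigl(I+\tau\sum_{i\in U}a_ia_i^\top\Bigr)\le\Bigl(1+\frac{N_*^2}{\eps^2}\Bigr)^d.
\]
Since $\log(1+\tau\mu^2)\ge\tau^2/48$, we obtain $N\le3m/2\le144\,d\,\tau^{-2}\log(1+N_*^2/\eps^2)<N_*$.
\end{proof}

\subsection{Control of the Center's Displacement}

\begin{lem}\label{lem:move}
Algorithm~\ref{alg:insert} satisfies Condition~\ref{cond:inner}(b).
\end{lem}
\begin{proof}
Mark the potential, the functions $\phi_i$, and the ranges of the later state with a superscript $+$. Put $\delta_i=\ip{a_i}{z'-z}$. Let $\mathcal C$ be the set of cuts appended or relaxed between the two states. Each of them contributes at least $\lambda_i^+/2$ to the increase of the load, so $\sum_{i\in\mathcal C}\lambda_i^+\le2k$. By Lemma~\ref{lem:invariants}, $\Phi^+(z')-\Phi(z)\le\tau k\le k$.

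Set $\phi_i=0$ and $v_i=0$ for the appended cuts. Expanding $\frac12\|z'\|^2$ around $z$ and using \eqref{eq:kkt},
\[
\Phi^+(z')-\Phi(z)=\frac12\|z'-z\|^2+\sum_{i\notin\mathcal C}\frac{\tau\delta_i^2}{2\lambda_i}+\sum_{i\in\mathcal C}\bigl[\phi_i^+(r_i(z'))-\phi_i(r_i(z))-v_i\delta_i\bigr].
\]
By Lemma~\ref{lem:invariants}, the first two terms in a bracket have absolute value at most $3\lambda_i^+/2$ each. For a cut present in both states, $|\delta_i|\le2\lambda_i^+$, so the third term has absolute value at most $3\lambda_i^+$. The last sum is therefore at least $-12k$, and
\[
\|z'-z\|^2+\sum_{i\notin\mathcal C}\frac{\tau\delta_i^2}{\lambda_i}\le26k.
\]
The matrix $\bar H$ involves only the cuts of the earlier state. Those outside $\mathcal C$ satisfy $1/\bar\lambda_i\le M/\lambda_i$. Those in $\mathcal C$ satisfy $\tau\delta_i^2/\bar\lambda_i\le(\lambda_i^+)^2$. Hence $\|z'-z\|_{\bar H}^2\le26Mk+4k^2\le30Mk$.
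\end{proof}

\subsection{Batched Implementation and Total Complexity}\label{sec:total}

We call appending or relaxing a cut an \emph{event}. Each event increases the load by at least one. We abandon a run as soon as the load reaches $N_*$, so a run has at most $N_*$ events.

\begin{lem}\label{lem:cost}
Fix $\eta>0$. A round of Algorithm~\ref{alg:outer} with parameter $k$ and $E$ events makes $\tO(k^3)$ oracle calls and can be implemented with $\tO(d^{29/15+\eta}(k+E))$ other operations.
\end{lem}
\begin{proof}
The batch has size $(\lfloor k\rfloor+1)q=\tO(k^3)=\tO(M)$. By a \emph{block product} we mean a product covered by Lemma~\ref{lem:mm}, which costs $\tO(d^{29/15+\eta}k)$. We show that the round costs no more than $\gO(1+E/k)$ block products.

Let $B$ be the matrix whose rows are the $d$ coordinate vectors, the vectors $a_i$, and the subgradients of the current batch. It has $n=\tO(d)$ rows. We store $Bz$, the matrix $\Pi=BH^{-1}B^\top$, and $\bar H^{-1}$. The first $d$ entries of $Bz$ form $z$, and the first $d$ columns of $\Pi$ form $BH^{-1}$.

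\emph{Sampling.} If $\xi\in\R^d$ and $\zeta\in\R^m$ are independent standard Gaussian vectors, then
\[
\bar H^{-1}\Bigl(\xi+\sum_i\sqrt{\tau/\bar\lambda_i}\,\zeta_ia_i\Bigr)\sim\gN(0,\bar H^{-1}).
\]
The whole batch is thus generated by two block products. After the queries, $\gO(1)$ further block products give the new rows and columns of $\Pi$ and the new entries of $Bz$.

\emph{Scanning.} A test for closeness reads one entry of $Bz$ and one diagonal entry of $\Pi$. An event adds $\theta B_j^\top B_j$ to $H$, for a scalar $\theta$ and a row $B_j$ of $B$. If $\pi$ is the current $j$th column of $\Pi$, the Sherman--Morrison formula gives the update
\[
\Pi\gets\Pi-\frac{\theta}{1+\theta\pi_j}\pi\pi^\top.
\]
We apply it at once to a separate copy of the diagonal, and otherwise leave it pending. Pending updates are applied by one block product whenever $\lceil k\rceil$ of them have accumulated, and at the end of the round. A current column of $\Pi$ can therefore be computed in $\gO(nk)$ operations.

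Appending a cut moves the center by $-(1-\tau\mu^2)H^{-1}a/(1+\tau\mu^2)$, where $H$ is the metric before the event. So $Bz$ changes by a multiple of $\pi$. The cuts to be relaxed are read from $Bz$ in $\gO(n)$ operations, and relaxing them does not change $Bz$. Apart from the block products, an event thus costs $\gO(nk)=\tO(d^{37/30})$, which is within the stated bound.

\emph{Finishing.} We delete the unused rows of the batch and rescale the inserted ones, in $\gO(n^2)$ operations. The change of $\bar H$ has rank at most $k+2$. The Woodbury formula updates $\bar H^{-1}$ with $\gO(1)$ block products and $\gO(dk^2)$ further operations. A restart copies $H^{-1}$ from $\Pi$.
\end{proof}

We can now assemble the two loops.

\begin{thm}[Full version of Theorem~\ref{thm:main}]\label{thm:full}
Fix $\eta>0$. Under Assumptions \ref{asm:X} and \ref{asm:f}, an $\eps$-solution can be found with probability at least $1-\beta$ using $\tO(d^{22/15})$ oracle calls, made in $\tO(d^{14/15})$ batches, and $\tO(d^{44/15+\eta})$ other operations.
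\end{thm}
\begin{proof}
Lemmas \ref{lem:load} and \ref{lem:move} verify Condition~\ref{cond:inner}, so Theorem~\ref{thm:outer} applies. Every round has $M_0^{1/3}\le k_t\le M_1^{1/3}$. By \eqref{eq:sumk}, one run has $\tO(d/M_0^{1/3})=\tO(d^{14/15})$ rounds. By Lemma~\ref{lem:cost}, the numbers of oracle calls and of other operations are, respectively,
\[
\tO\Bigl(\sum_tk_t^3\Bigr)=\tO\bigl(dM_1^{2/3}\bigr)=\tO\bigl(d^{22/15}\bigr),\qquad
\tO\Bigl(d^{29/15+\eta}\Bigl(N_*+\sum_tk_t\Bigr)\Bigr)=\tO\bigl(d^{44/15+\eta}\bigr).
\]

It remains to reduce \eqref{eq:prob} to level problems. The function $\tilde f=f+G\operatorname{dist}(\cdot,\gX)$ is convex and $2G$-Lipschitz, and one oracle call gives its value and a subgradient. It equals $f$ on $\gX$ and satisfies $f(\operatorname{Proj}_\gX y)\le\tilde f(y)$ for all $y$. After a translation and a rescaling, it therefore suffices to minimize, to a relative accuracy $3\eps'$ with $\eps'=\eps/(6GD)$, a $1$-Lipschitz convex function $f$ that attains its minimum $f^*$ in the unit ball.

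Start with $\ell_-=f(0)-1$, $\ell_+=f(0)$, and $\hat y=0$. Solve the level problem with accuracy $\eps'$ at $\ell=(\ell_-+\ell_+)/2$. If it returns a point, store that point as $\hat y$ and set $\ell_+=\ell$. Otherwise set $\ell_-=\ell$. This preserves $f^*\ge\ell_--\eps'$ and $f(\hat y)\le\ell_++\eps'$. After $\lceil\log_2(1/\eps')\rceil$ runs, $f(\hat y)\le f^*+3\eps'$. We divide the failure probability equally among the runs and return the projection of $\hat y$ onto $\gX$.
\end{proof}

Since $44/15<2.94$, Theorem~\ref{thm:main} follows.

\begin{proof}[Proof of Corollary~\ref{cor:vi}]
Let $h(t)=t^2$ for $0\le t\le1$ and $h(t)=2t-1$ for $t>1$. Define
\[
f(x)=h\bigl(\sqrt{\ip{Jx}{x}}\bigr)+\ip cx+\max_{w\in\gX}\ip{-Jx-c}{w}.
\]
The square root is a seminorm bounded by $\|x\|$, so $f$ is convex and $4$-Lipschitz. On $\gX$ it equals the gap $\max_{w\in\gX}\ip{Jx+c}{x-w}$. Its minimum over $\gX$ is zero, because a continuous VI on a nonempty compact convex set has a solution. Values and subgradients at a batch of points require one linear optimization per point and $\gO(1)$ block products with $J$ and $J^\top$. These products fit within the bound of Lemma~\ref{lem:cost}, so Theorem~\ref{thm:full} gives the claim.
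\end{proof}

\section{Conclusion and Future Work}

We have shown that a black-box convex function can be minimized to high accuracy with $\tO(d^{2.94})$ operations and $\tO(d^{22/15})$ oracle calls. We do not expect the exponent $2.94$ to be optimal. Our analysis assumes exact arithmetic and relies on fast rectangular matrix multiplication. It remains open whether subcubic cost is possible with only $\tO(d)$ oracle calls. It also remains open for general monotone operators, since our outer loop depends on the convexity of sublevel sets.

\begin{thebibliography}{99}
\bibitem{angluin88} D.~Angluin. Queries and concept learning. \emph{Machine Learning}, 2, 1988.
\bibitem{ass19} Y.~Arjevani, O.~Shamir, and R.~Shiff. Oracle complexity of second-order methods for smooth convex optimization. \emph{Mathematical Programming}, 178, 2019.
\bibitem{av95} D.~S.~Atkinson and P.~M.~Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. \emph{Mathematical Programming}, 69, 1995.
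\bibitem{borell75} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Inventiones Mathematicae}, 30, 1975.
\bibitem{bjlls19} S.~Bubeck, Q.~Jiang, Y.~T.~Lee, Y.~Li, and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. In \emph{NeurIPS}, 2019.
\bibitem{chjjs22} Y.~Carmon, D.~Hausler, A.~Jambulapati, Y.~Jin, and A.~Sidford. Optimal and adaptive Monteiro--Svaiter acceleration. In \emph{NeurIPS}, 2022.
\bibitem{cls19} M.~B.~Cohen, Y.~T.~Lee, and Z.~Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.
\bibitem{dcj23} N.~Doikov, E.~M.~Chayti, and M.~Jaggi. Second-order optimization with lazy Hessians. In \emph{ICML}, 2023.
\bibitem{dbw12} J.~C.~Duchi, P.~L.~Bartlett, and M.~J.~Wainwright. Randomized smoothing for stochastic optimization. \emph{SIAM Journal on Optimization}, 22, 2012.
\bibitem{ehrhard83} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Mathematica Scandinavica}, 53, 1983.
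\bibitem{hak07} E.~Hazan, A.~Agarwal, and S.~Kale. Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning}, 69, 2007.
\bibitem{jst24} A.~Jambulapati, A.~Sidford, and K.~Tian. Closing the computational-query depth gap in parallel stochastic convex optimization. arXiv:2406.07373, 2024.
\bibitem{jlsw20} H.~Jiang, Y.~T.~Lee, Z.~Song, and S.~C.-w.~Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.
\bibitem{kg22} D.~Kovalev and A.~Gasnikov. The first optimal acceleration of high-order methods in smooth convex optimization. In \emph{NeurIPS}, 2022.
\bibitem{lan15} G.~Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. \emph{Mathematical Programming}, 149, 2015.
\bibitem{ls70} H.~J.~Landau and L.~A.~Shepp. On the supremum of a Gaussian process. \emph{Sankhy\=a, Series A}, 32, 1970.
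\bibitem{legall12} F.~Le Gall. Faster algorithms for rectangular matrix multiplication. In \emph{FOCS}, 2012.
\bibitem{lsw15} Y.~T.~Lee, A.~Sidford, and S.~C.-w.~Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.
\bibitem{lr83} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoretical Computer Science}, 23, 1983.
\bibitem{ms13} R.~D.~C.~Monteiro and B.~F.~Svaiter. An accelerated hybrid proximal extragradient method for convex optimization and its implications to second-order methods. \emph{SIAM Journal on Optimization}, 23, 2013.
\bibitem{nem94} A.~Nemirovski. On parallel complexity of nonsmooth convex optimization. \emph{Journal of Complexity}, 10, 1994.
\bibitem{ny83} A.~Nemirovski and D.~Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
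\bibitem{prekopa73} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Scientiarum Mathematicarum}, 34, 1973.
\bibitem{sankowski04} P.~Sankowski. Dynamic transitive closure via dynamic matrix inverse. In \emph{FOCS}, 2004.
\bibitem{vaidya96} P.~M.~Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Mathematical Programming}, 73, 1996.
\bibitem{zhang26match} H.~Zhang, W.~Wu, C.~Zhang, C.~Fang, H.~Li, and Z.~Lin. Matching higher-order oracle complexity for smooth monotone variational inequalities. arXiv:2609.13462, 2026.
\bibitem{zhang26opt} X.~Zhang, L.~Chen, L.~Pan, C.~Liu, J.~Yang, and J.~Zhang. Optimal high-order methods for solving monotone variational inequalities. arXiv:2609.23557, 2026.
\end{thebibliography}

\end{document}
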